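\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}

\title[Speed and diffusion constant of an exclusion front]{Speed and diffusion constant of the front in an exclusion reactive dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reaction $X+Y\to2X$ on the integer lattice, when the particles move by symmetric exclusion and an encounter produces a reaction with probability $p$. On a fully occupied lattice the front is pulled for small $p$. We find its speed up to a relative error $o(|\log p|^{-3})$, and we prove that the variance in its central limit theorem is asymptotic to $16\pi^4/(3|\log p|^3)$. We also find the asymptotics of its cumulant generating function. In all these results time tends to infinity before $p$ tends to zero. They confirm predictions of Brunet, Derrida, Mueller and Munier for this lattice gas. For $p=1$ and any density of $Y$ particles, we show that the invariant measure seen from the front is a Bernoulli measure and that the speed equals the density.
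\end{abstract}

\maketitle

\section{Introduction}

The long time motion of a one-dimensional reactive front is described by two numbers: its speed, and the variance in its central limit theorem. For the reaction $X+Y\to2X$ their existence has been proved in several microscopic models. For independent random walks see \cite{ks}, \cite{cqr} and \cite{br}, and see \cite{ds} for linear growth with unequal jump rates. For the exclusion dynamics, motivated by the simulations of \cite{mskb}, Jara, Moreno and Ram\'\i rez \cite{jmr} proved a law of large numbers and a central limit theorem when the $Y$ particles are static. These works obtain the constants from sub-additivity or from regeneration times, and do not determine their values.

The values are the main concern of the physical theory of pulled fronts, reviewed in \cite{pa}. Suppose that the reaction is slow, so that the front contains a large number $N$ of particles and follows to first order the equation $u_t=u_{xx}+u(1-u)$. Brunet and Derrida \cite{bd} predicted a speed close to $2-\pi^2/\log^2N$. Brunet, Derrida, Mueller and Munier \cite{bdmm} predicted that $\log N$ should here be replaced by $\log N+3\log\log N$, and that the $n$-th cumulant of the position, $n\ge2$, grows at rate $2\pi^2n!\,\zeta(n)/\log^3N$.

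The first prediction was proved by B\'erard and Gou\'er\'e \cite{bg} for branching random walks with selection. Mueller, Mytnik and Quastel \cite{mmq} proved it for the equation with white noise, with an error of the order of the $\log\log N$ term. Maillard \cite{ma} obtained the predicted fluctuations for branching Brownian motion with selection, from a prepared initial law and on time intervals of order $\log^3N$. As he points out, this does not determine the speed or the diffusion constant. For the exclusion dynamics, the best result we know is the convergence of the speed to $2$, due to Bramson, Calderoni, De Masi, Ferrari, Lebowitz and Schonmann \cite{bcdls}. An invariance principle for such a process is in \cite{cf}.

Here we consider the model of \cite{jmr} with a reaction probability $p\in(0,1]$. A site of $\mathbb Z$ is empty or holds one particle, $X$ or $Y$. Each $X$ particle tries to jump to each neighboring site at rate $1$. It moves if that site is empty. If the site holds a $Y$, the two particles are exchanged and the $Y$ becomes an $X$ with probability $p$. Initially the $X$ particles lie in a left half-line, and each site to the right of it holds a $Y$ independently with probability $\rho$. The case $p=1$ is that of \cite{jmr}.

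Our main result concerns the full lattice, where $\rho=1$ and every site which does not hold an $X$ holds a $Y$. This is the process of \cite{bcdls}. Put $N=((1-p)/2p)^{1/2}$, divide space by $N$ and multiply time by $2p$. The sites form $\Lambda=N^{-1}\mathbb Z$, and we write $x^\pm=x\pm1/N$. The indicator $\eta$ of the $X$ particles has the generator
\begin{align*}
\cL f(\eta)={}&N^2\sum_x\big(f(\sigma_{x,x^+}\eta)-f(\eta)\big)\\
&+\frac12\sum_x\sum_{x'=x^\pm}\eta(x)(1-\eta(x'))\big(f(\eta+\delta_{x'})-f(\eta)\big),
\end{align*}
where $\sigma_{x,x^+}$ exchanges two sites. Let $\Omega$ be the set of configurations having a rightmost $X$ particle. Call $r(\eta)$ its position, and put $r_t=r(\eta_t)$.

Let $U$ be the decreasing solution of $U''+2U'+U(1-U)=0$ joining $1$ to $0$. It is classical that exactly one of its translates satisfies
\begin{equation}\label{U}
U(\xi)=e^{-\xi}\big(A\xi+O(e^{-\xi/2})\big),\qquad \xi\to\infty,
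\end{equation}
for some $A>0$. We choose this translate, and define $L$ as the large root of
\begin{equation}\label{L}
NA^2e^{-L}=\frac{2\pi^2}{L^3}=:\kappa .
\end{equation}
Thus $L=\log N+3\log\log N+\log(A^2/2\pi^2)+o(1)$. Euler's constant is denoted by $\gamma_E$.

\begin{theorem}\label{t1}
Consider the full lattice. There are $N_0,\delta,\theta_0>0$ such that the following statements hold for $N\ge N_0$ and every initial condition in $\Omega$.
\begin{itemize}
\item[(i)] There are $v$ and $\sigma^2$, depending only on $N$, such that $r_t/t\to v$ a.s., $\Var(r_t)/t\to\sigma^2$, and $t^{-1/2}(r_t-vt)$ converges in law to a centered Gaussian of variance $\sigma^2$.
\item[(ii)] As $N\to\infty$,
$$
v=2-\frac{\pi^2}{L^2}+\frac{2\pi^2\gamma_E}{L^3}+O(L^{-3-\delta})
\qquad\text{and}\qquad
\sigma^2=\frac{2\pi^4+o(1)}{3\log^3N}.
$$
\item[(iii)] For $|\theta|\le\theta_0$,
$$
\limsup_{t\to\infty}\Big|\frac1t\log\E\, e^{\theta(r_t-vt)}-\frac{2\pi^2}{L^3}\sum_{n\ge2}\zeta(n)\theta^n\Big|\le L^{-3-\delta}.
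$$
\end{itemize}
\end{theorem}

In particular,
$$
v=2-\frac{\pi^2}{\big(\log N+3\log\log N+\gamma_E+\log(A^2/2\pi^2)\big)^2}+o(\log^{-3}N).
$$
In the original units the speed is $v\sqrt{2p(1-p)}$, and the variance is $(1-p)\sigma^2\sim16\pi^4/(3|\log p|^3)$. Part (iii) is the prediction on the cumulants in generating function form. We do not prove the convergence of the individual cumulants of order three and higher.

The second result is elementary, but we have not found it in the literature. It identifies the limits in \cite{jmr}, where the front is the rightmost visited site and the original units are used.

\begin{theorem}\label{t2}
Let $p=1$ and $0<\rho<1$. The nontrivial invariant measure of the process seen from the front is the product Bernoulli measure of density $\rho$. The speed of the front is $\rho$, and particles are activated at the asymptotic rate $\rho^2$.
\end{theorem}

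The case where both $p<1$ and $\rho<1$ is not treated.

The proof of Theorem \ref{t1} does not use regeneration times. We replace $r_t$ by two smoothed positions, built from traveling waves which vanish slightly behind and slightly ahead of the bulk of the front. The drift of the first is bounded from above, and that of the second from below. Both bounds become sharp once we have a \emph{lower} bound on the density, and this bound is needed only in probability. Self-duality then allows us to take the limit $t\to\infty$ first in the variance.

Several ingredients come from earlier work. Waves with a cutoff are the comparison functions of \cite{bd} and \cite{mmq}. They also describe the survival probability of a branching process with absorption \cite{dsi}. The sine weight and the choice of $L$ come from \cite{bbs} and \cite{ma}. Locating a noisy front by fixing its integral against a backward wave is an idea of Hallatschek \cite{ha}.

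In section \ref{s2} we define the smoothed fronts and state two estimates, from which Theorem \ref{t1} is deduced in section \ref{s3}. Theorem \ref{t2} is also proved there. The first estimate is proved in sections \ref{s4} and \ref{s5}, and the second in section \ref{s6}.

\section{Duality and smoothed fronts}\label{s2}

Except in subsection \ref{pt2}, the lattice is full and $N$ is large. The positive constants $c,C$ depend neither on $N$ nor on the configuration. We put
$$\ell=(\log L)^2 .$$
Then $e^{-c\ell}$ is smaller than any power of $1/L$, and $e^{C\ell}$ is smaller than any positive power of $N$.

\subsection{Graphical construction}
We identify $\eta$ with the set of its $X$ particles. Place exchanges at rate $N^2$ on each bond, and birth arrows at rate $1/2$ on each oriented bond. This construction is monotone, and its law is invariant under time reversal. Hence the process is self-dual. If $\hat\eta_t$ is the process started from $\Lambda\cap(-\infty,0]$, then
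\begin{equation}\label{dual}
\Pp_\eta[r_t\ge y]=\Pp[\,\eta\cap(y-\hat\eta_t)\ne\emptyset\,],\qquad y\in\Lambda .
\end{equation}

Let $\eta^\circ_t\subset\eta_t$ be the process obtained by ignoring the arrows. Let $\Delta_Nf(x)=N^2(f(x^+)+f(x^-)-2f(x))$ and $P_t=e^{t\Delta_N}$. Liggett's comparison inequality \cite[Proposition VIII.1.7]{li} gives, for $0\le f\le1$ and $K\subset\Lambda$,
\begin{equation}\label{neg}
\begin{gathered}
\E\prod_{x\in\eta_t^\circ}f(x)\le\prod_{x\in\eta}P_tf(x),\qquad
\Pp[K\subset\eta_t^\circ]\le\prod_{x\in K}P_t\eta(x),\\
\Pp[K\cap\eta_t^\circ=\emptyset]\le\prod_{x\in K}(1-P_t\eta(x)).
\end{gathered}
\end{equation}

For $1/N\le h\le2$ let $k_h(x)=(N\sqrt h)^{-1}e^{-3|x|/\sqrt h}$. The kernel of $P_t$ is at most $Ck_h$ for $h\le t\le2h$. Also, $|P_t\eta(x^+)-P_t\eta(x)|\le C/(N\sqrt t)$ for all $t>0$. Dropping the factor $1-\eta(x')$ in the birth rate gives $\E\eta_t\le e^tP_{t(1+N^{-2}/2)}\eta$. By Duhamel's formula and (\ref{neg}) it follows that
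\begin{equation}\label{mom}
\begin{gathered}
\E\eta_h\le Ck_h*\eta,\qquad \E(\eta_h-\eta_h^\circ)\le Ch\,k_h*\eta,\\
\E[\eta_h(x)\eta_h(x^+)]\le C\,k_h*\eta(x)\,\big(k_h*\eta(x)+h\big).
\end{gathered}
\end{equation}
Finally we define $B_y(\eta)=\sum_x\eta(x)e^{x-y}$, and note that
\begin{equation}\label{kB}
k_h*\eta(x)\le B_y(\eta)\,e^{y-x}/(N\sqrt h).
\end{equation}

\subsection{Waves with a cutoff}
For large $M$ put $\omega_M=\pi/M$, $\gamma_M=(1-\omega_M^2)^{1/2}$ and $v_M=2\gamma_M$.

\begin{lemma}\label{wave}
There is a decreasing solution $W=W_M$ of
$$W''+v_MW'+W(1-W)=0$$
on $(-\infty,M]$ with $W(-\infty)=1$ and $W(M)=0$. The functions $\varphi=e^{\gamma_M\xi}W$ and $q=-W'/(1-W)$ satisfy the following estimates, uniformly in $M$.
\begin{itemize}
\item[(i)] For some $\alpha=A+O(M^{-2})$ and all $0\le\xi\le M$,
$$\varphi=\alpha\,\omega_M^{-1}\sin(\omega_M\xi)+O(e^{-\xi/2}),\qquad \varphi'=\alpha\cos(\omega_M\xi)+O(e^{-\xi/2}).$$
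Moreover $W/U=1+O(1/M)$ on $(-\infty,\sqrt M]$.
\item[(ii)] $\varphi'\ge0$ on $(-\infty,2M/5]$, and $\varphi'\ge c\varphi$ on $(-\infty,1]$.
\item[(iii)] $W/3\le q\le1/2$ everywhere, and $q^2\le W$ on $(-\infty,2M/5]$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $M$. Take the trajectory which leaves $(W,W')=(1,0)$ towards $W<1$. It decreases until it reaches $0$, because $W''<0$ at a critical point with $0<W<1$. The unstable manifold depends smoothly on $\gamma=1+O(\omega^2)$. So for any fixed $\xi_1$ we may parametrize it in such a way that $(W,W')=(U,U')+O(\omega^2)$ on $(-\infty,\xi_1]$. Since $\varphi''+\omega^2\varphi=e^{-\gamma\xi}\varphi^2$,
$$
\varphi(\xi)=\int_{-\infty}^\xi\frac{\sin\omega(\xi-u)}{\omega}\,e^{-\gamma u}\varphi(u)^2\,du .
$$
The same formula holds for $e^\xi U$ with $\omega=0$, and comparison with (\ref{U}) gives
\begin{equation}\label{Uint}
\int U^2e^\xi\,d\xi=A,\qquad \int \xi\,U^2e^\xi\,d\xi=0 .
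\end{equation}
If $\xi_1$ is large, a continuity argument gives $|\varphi|\le C\xi$ on $[\xi_1,\infty)$. Gronwall's lemma then gives $|\varphi-e^\xi U|\le C\omega^2\xi^3$ there. Extending the integral to $+\infty$ we get
$$\varphi=\alpha\,\omega^{-1}\sin\omega\xi+\alpha'\cos\omega\xi+O(e^{-\xi/2}),$$
and likewise for $\varphi'$. By (\ref{Uint}), $\alpha=A+O(\omega^2)$ and $\alpha'=O(\omega^2)$. A translation by $O(\omega^2)$ puts the first zero at $M$ and proves (i).

Part (ii) follows from $\varphi''=(W-\omega^2)\varphi$ on $(-\infty,\xi_1]$, and from (i) beyond $\xi_1$.

For (iii), note that $q'=W-2\gamma q-q^2$ and $q(-\infty)=\sqrt{1+\gamma^2}-\gamma<1/2$. As $q'<0$ when $q=1/2$, we have $q\le1/2$. Then $q'\ge W-3q$, and since $W$ decreases, $q\ge W/3$. If $W\ge1/4$, clearly $q^2\le W$. If $W<1/4$ and $\xi\le2M/5$, part (ii) gives $q\le W/(1-W)\le\sqrt W$.
\end{proof}

By the lemma, $W$ is comparable to $e^{-\xi}\min(1+\xi,M-\xi)$ on $[0,M]$, and $|W'(M)|=Ae^{-M}(1+O(1/M))$. The equation and part (iii) show that the derivatives of $W$ of order up to four are $O(|W'|)$. We extend $W$ and $q$ by $0$ to the right of $M$.

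\subsection{Smoothed fronts}
A superscript $\pm$ will refer to $M=L\pm\ell$. From now on $\omega=\omega_L$ and $\gamma=\gamma_L$. Note that
\begin{equation}\label{vpm}
v_{L\pm\ell}=v_L\pm\kappa\ell+O(\kappa\ell^2/L).
\end{equation}
Let $z^\pm=-\log(1-W^\pm)$, and for $y\in\mathbb R$ define
$$
Z^\pm_y(\eta)=\sum_x\eta(x)z^\pm(y-x),\qquad F_y^\pm=e^{-Z_y^\pm},\qquad
\Phi^\pm_\theta(\eta)=\int e^{\theta y}\,dF^\pm_y(\eta).
$$
Here $y\mapsto F_y^\pm$ is a distribution function. The \emph{smoothed front} $y^\pm(\eta)$ is the point where $Z^\pm_y(\eta)=1$. We also need the linear functional
$$
G_y(\eta)=\sum_x\eta(x)g(y-x),\qquad g(\xi)=A\omega^{-1}\sin(\omega\xi)e^{-\gamma\xi}1_{[0,L]}(\xi).
$$

\begin{lemma}\label{static}
There is a $\theta_0\in(0,1/40]$ such that for every $\eta\in\Omega$ the following hold.
\begin{itemize}
\item[(i)] For $u\ge0$, $Z^\pm_{y^\pm+u}\le e^{-cu}$ and $Z^\pm_{y^\pm-u}\ge1+cu$. For $|\theta|\le2\theta_0$, $\Phi^\pm_\theta=\exp(\theta y^\pm+O(|\theta|))$.
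\item[(ii)] $B_{y^+}\le C$, $B_{y^-}\le Ce^\ell$, $y^+-2L\le r\le y^++C$, and $-C\le y^+-y^-\le2\ell$.
\item[(iii)] $|Z^\pm_{y+d}-e^{-d}G_y|\le C\ell e^{-d}B_y$ for $|d|\le\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{wave}(iii), $-\partial_yZ_y=\sum_x\eta(x)q(y-x)\ge c\min(Z_y,1)$. This gives the bounds on $Z$, and so exponential tails for $dF_y$ around $y^\pm$. Part (i) follows.

Since $z(\xi)\ge c|\xi|$ for $\xi<0$, we have $r\le y^\pm+C$. Since $Z_{y^+}>0$, we have $r>y^+-L-\ell$. On $[-C,M-1]$ we have $z\ge ce^{-\xi}$, and the sites with $y^\pm-x>M-1$ contribute at most $CNe^{-M}\le Ce^{\mp\ell}$ to $B_{y^\pm}$. This bounds $B_{y^\pm}$. From $z^+\le CLe^{-\xi}$ we get $y^+\le y^-+2\ell$. From $z^-\le Cz^+$ on $[-C,\infty)$ we get $Z^-_{y^+}\le C$, so that $y^-\le y^++C$ by (i).

For (iii), Lemma \ref{wave}(i) gives $|z^\pm-g|\le C\ell e^{-\xi}$ on $\mathbb R$. Also $|g(\xi+d)-e^{-d}g(\xi)|\le C\ell e^{-\xi-d}$.
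\end{proof}

We shall decrease $\theta_0$ once more in Lemma \ref{pair}.

\subsection{The two main estimates}
Let $\psi=\Gamma'/\Gamma$, so that
$$-\theta\psi(1-\theta)=\gamma_E\theta+\sum_{n\ge2}\zeta(n)\theta^n.$$

\begin{proposition}\label{expmom}
There is a $\delta_0\in(0,1)$ such that for all $\eta\in\Omega$, $t\ge0$ and $|\theta|\le\theta_0$,
$$
\Big|\log\E_\eta e^{\theta(y^+(\eta_t)-y^+(\eta)-v_Lt)}+\kappa t\,\theta\psi(1-\theta)\Big|\le C|\theta|\big(\ell+\kappa L^{-\delta_0}t\big).
$$
\end{proposition}

Let $\hat r_t=r(\hat\eta_t)$. Let $D_t$ be the width of $\hat\eta_t$, that is, the least $D\ge0$ such that all sites up to $\hat r_t-D$ are occupied. Put $H_t(\eta)=\E_\eta r_t$.

\begin{proposition}\label{memory}
(i) For all $t\ge0$ and $K\ge CL^2$, $\Pp[D_t>K]\le e^{-c\sqrt K}$.

(ii) There is a $t_0(N)$ such that for $t\ge t_0(N)$, the oscillation of $H_t-y^+$ over $\Omega$ is at most $C\ell$.
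\end{proposition}

\section{Proof of theorems 1 and 2}\label{s3}

\subsection{Proof of theorem 1}
By (\ref{dual}), for any initial condition $r_t-r_0$ lies stochastically between $\hat r_t-D_t$ and $\hat r_t$. By Proposition \ref{memory}(i), $\E D_t^2\le CL^4$. Put $m_t=\E\hat r_t$ and $V(t)=\Var\hat r_t$. The quantile coupling gives, uniformly in $\eta$ and $t$,
\begin{equation}\label{crudeH}
H_t(\eta)=r(\eta)+m_t+O(L^2),\qquad \sqrt{\Var_\eta r_t}=\sqrt{V(t)}+O(L^2).
\end{equation}
By the Markov property $m_{t+t'}=m_t+m_{t'}+O(L^2)$. Hence $m_t=vt+O(L^2)$ for some $v$.

Fix $T$ and $n$, and consider the martingale
$$\mathcal M_j=\E[r_{nT}|\cF_{jT}]=H_{(n-j)T}(\eta_{jT}),\qquad 0\le j\le n.$$
By (\ref{crudeH}), its increments have conditional standard deviation $\sqrt{V(T)}+O(L^2)$. The process $r_t$ makes steps $\pm1/N$ at a bounded rate. So the increments have conditional third moments bounded in terms of $N$ and $T$, and the times between multiples of $T$ play no role in the limits below. All limit points of $(\Var r_t/t)^{1/2}$ are therefore within $CL^2T^{-1/2}$ of $(V(T)/T)^{1/2}$. Letting $T\to\infty$ shows that $\sigma^2$ exists.

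Expand the conditional characteristic functions of the increments to second order. This shows that the limit points of $\E\exp(iu\,t^{-1/2}(r_t-vt))$ are within $C(N,u)T^{-1/2}$ of $e^{-\sigma^2u^2/2}$. As $T$ is arbitrary, the central limit theorem follows. The a.s.\ convergence follows from Chebyshev's inequality along $t=n^2$ and the bound on the jump rate. This proves (i).

Divide the inequality of Proposition \ref{expmom} by $|\theta|$, let $\theta\to0$, and recall that $|r-y^+|\le2L$. We obtain $v=v_L+\kappa\gamma_E+O(\kappa L^{-\delta_0})$. This is the formula for $v$, since $v_L=2-\pi^2/L^2+O(L^{-4})$. The same proposition gives (iii), for any $\delta<\delta_0$.

It remains to compute $\sigma^2$. Take $K=L^{\delta_0}$ and $T=K/\kappa$, and let
$$
R=K^{-1/2}\big(y^+(\eta_T)-y^+(\eta)-(v_L+\kappa\gamma_E)T\big).
$$
Proposition \ref{expmom} gives $\log\E_\eta e^{uR}=\zeta(2)u^2+O(\ell K^{-1/2})$ for $|u|\le1$. Hence $\Var_\eta R\to2\zeta(2)$ as $N\to\infty$, uniformly in $\eta$.

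Now use the martingale $\mathcal M_j$ with this $T$. When $(n-j)T\ge t_0(N)$, Proposition \ref{memory}(ii) shows that $\mathcal M_j$ equals $y^+(\eta_{jT})$ plus a constant, up to an error $O(\ell)$. So $\mathcal M_j-\mathcal M_{j-1}$ has conditional variance
$$
\Big(\sqrt{(2\zeta(2)+o(1))K}+O(\ell)\Big)^2=(2\zeta(2)+o(1))\,\kappa T .
$$
The number of other indices $j$ does not grow with $n$. Letting $n\to\infty$ we get $\sigma^2=(2\zeta(2)+o(1))\kappa$, which completes (ii). \qed

\subsection{Proof of theorem 2}\label{pt2}
We use Theorems 1 and 2 of \cite{jmr}. The first states that, when the site of the front is initially occupied, the front and the number of activated particles obey strong laws whose limits do not depend on the initial condition. The second states that the process seen from the front has exactly two invariant measures, one of them concentrated on the empty configuration.

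Seen from the front, the $X$ particles perform symmetric exclusion on $\{\dots,-1,0\}$, which preserves the Bernoulli measure $\nu_\rho$. In addition, at rate $\eta(0)$ the front advances and $\eta$ is replaced by
$$
\eta'=(\dots,\eta(-2),\eta(-1),\beta,1),
$$
where $\beta$ is an independent Bernoulli variable of parameter $\rho$. If $\eta$ has law $\nu_\rho(\,\cdot\,|\eta(0)=1)$, so does $\eta'$. Therefore $\int\eta(0)\,\E[f(\eta')-f(\eta)]\,d\nu_\rho=0$ for every bounded $f$. The advance of the front is a bounded perturbation of the exclusion generator, so $\nu_\rho$ is invariant.

Starting from $\nu_\rho$, the mean advance by time $t$ is $\rho t$, and the mean number of activations is $\rho^2t$. Both quantities are dominated by a Poisson process of rate $1$. The site of the front is occupied at some finite time, after which the strong laws apply. By uniform integrability their limits are $\rho$ and $\rho^2$. \qed

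\section{Drift of the smoothed fronts}\label{s4}

Let $|\theta|\le2\theta_0$. We drop $\theta$ and the sign $\pm$ from the notation when no confusion is possible. Put $\varpi=W-q^21_{(-\infty,2M/5]}$, so that $0\le\varpi\le W$. Define
\begin{align*}
\cS&=|W'(M)|\sum_x\eta(x)\int N\big(1-N|y-x-M|\big)_+\,e^{\theta y}F_y\,dy,\\
\cP&=\sum_x\eta(x)\eta(x^+)\int\varpi(y-x)\,e^{\theta y}F_y\,dy .
\end{align*}
The term $\cS$ comes from particles crossing the cutoff, and $\cP$ from suppressed births. Since $W\le3q$ and $\partial_yF_y=F_y\sum_x\eta(x)q(y-x)$, we have $0\le\cP\le3\Phi$.

\begin{lemma}\label{gen}
For both signs,
$$\cL\Phi=\theta\big(v_M\Phi+\cS-\cP+O(N^{-1/5})\Phi\big).$$
Moreover $\cS^+\le e^{-\ell/2}\Phi^+$.
\end{lemma}

\begin{proof}
We first bound $\bar\cS=|W'(M)|\sum_x\eta(x)e^{\theta(x+M)}F_{x+M+1}$, which satisfies $\cS\le C\bar\cS$. Split the sum according to whether $x+M\le y^\pm+\ell$ or not. In the first part use $\eta\le1$ and Lemma \ref{static}(i), and in the second use $F\le1$. This gives
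$$
\bar\cS\le Ce^{\theta y^\pm}\big(Ne^{-M}\ell e^{|\theta|\ell}+B_{y^\pm}e^{-(1-\theta)\ell}\big).
$$
So $\cS^+\le e^{-\ell/2}\Phi^+$, and $\bar\cS\le e^{2\ell}\Phi$ for both signs.

Write $w(x)=W(y-x)$, so that $F_y=\prod_{x\in\eta}(1-w(x))$. A direct computation gives
\begin{align*}
\frac{\cL F_y}{F_y}={}&-\sum_x\eta(x)\Big(\frac{\Delta_Nw(x)}{1-w(x)}+\frac{w(x^+)+w(x^-)}2\Big)\\
&+\sum_x\eta(x)\eta(x^+)\Big(\frac{w(x)+w(x^+)}2-\frac{N^2(w(x^+)-w(x))^2}{(1-w(x))(1-w(x^+))}\Big).
\end{align*}
Now $\Delta_Nw(x)$ is the integral of $N(1-N|x-\cdot|)_+$ against the measure $w''$. This measure has an atom of mass $|W'(M)|$ at $y-M$, which produces $\cS$. At distance more than $1/N$ from the atom, the equation for $W$ shows that the first bracket equals $v_Mq+O(q/N)$. The second bracket equals $W-q^2+O(q/N)$ there, which is $\varpi+O(N^{-1/5}q)$, because $q\le N^{-1/5}$ beyond $2M/5$. Within distance $1/N$ of the atom the remaining errors are $O(|W'(M)|)$.

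Finally, $\cL\Phi=-\theta\int e^{\theta y}\cL F_y\,dy$. The terms proportional to $q$ integrate to multiples of $\Phi$. The errors near the atom integrate to $O(\bar\cS/N)$.
\end{proof}

All exponential moments of $r_t$ are finite, so Dynkin's formula applies to $\Phi$. For the sign $+$ the term $\cP$ will be kept. For the sign $-$ it is negligible, because $F^-_y$ is very small unless the density is low ahead of the cutoff.

\begin{lemma}\label{pair}
Let $h=e^{-\ell/2}$. If $\theta_0$ is small enough, then for $t\ge h$,
$$\E\cP^-(\eta_t)\le CL^{-2}\,\E\cS^-(\eta_t)+e^{-\ell/8}\,\E\Phi^-(\eta_t).$$
\end{lemma}

\begin{proof}
Consider first the part of $\cP$ where $M-1/L<y-x\le M$. There $\varpi\le C|W'(M)|/L$ and $F_y\le F_{x+M}$. So this part is at most $CL^{-2}\cS$.

Let $\Pi_y(\eta)$ be the sum of $\eta(x)\eta(x^+)W(y-x)$ over the other sites, which we call far. Condition on $\eta_{t-h}=\eta$ and write $Z=Z_y(\eta)$. The particles $x'$ of $\eta$ with $y-x'\le M-1/2L$ each contribute at least $ce^{-M}/L$ to $Z$. So there are at most $CLe^MZ$ of them. All the other particles are at distance at least $1/2L\gg\sqrt h$ from the far sites. By (\ref{L}), at a far site
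$$
k_h*\eta(x)\le CL^4e^{-\ell}h^{-1/2}Z+C\exp(-e^{\ell/4}/L)\le h(1+Z).
$$
We have $|W'|\le CLW$ to the left of $M-1/2L$, and $W\le CLe^{-\xi}$ everywhere. The same splitting of the particles, with Lemma \ref{static}(ii), therefore gives
$$
\sum_{x\text{ far}}W(y-x)\,k_h*\eta(x)\le CZ+\min(1,e^{y^--y}).
$$
By (\ref{mom}),
\begin{equation}\label{b1}
\E\,\Pi_y(\eta_h)\le Ch(1+Z)\big(Z+\min(1,e^{y^--y})\big).
\end{equation}

On the other hand $F_y\Pi_y\le F_yZ_y\le CF_y^{1/2}$. Since $w$ is monotone, $P_hw\ge w/2$. Since $q\le1/2$, $P_h(1-w)\le C(1-w)$. Together these give $1-P_hw\le(1-w)^c$. By the first inequality in (\ref{neg}),
\begin{equation}\label{b2}
\E[F_y\Pi_y(\eta_h)]\le C\big(\E F_y(\eta_h^\circ)\big)^{1/2}\le Ce^{-cZ}.
\end{equation}
Use (\ref{b1}) for $y\ge y^-$, and the geometric mean of (\ref{b1}) and (\ref{b2}) for $y<y^-$. By Lemma \ref{static}(i), for small $\theta_0$,
$$
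\int e^{\theta y}\,\E[F_y\Pi_y(\eta_h)]\,dy\le Ce^{-\ell/4}e^{\theta y^-(\eta)}.
$$

It remains to remove the time lag. Lemma \ref{gen} with the sign $+$ and the exponent $\theta_0$ gives $\E y^+(\eta_h)\le y^+(\eta)+C$. With the sign $-$, the exponent $-\theta_0$ and the bound $\cP\le3\Phi$, it gives $\E y^-(\eta_h)\ge y^-(\eta)-C$. So $|\E y^-(\eta_h)-y^-(\eta)|\le2\ell+C$. By Jensen's inequality, $e^{\theta y^-(\eta)}\le Ce^{2|\theta|\ell}\E\Phi^-(\eta_h)$, and $2|\theta|\le1/10$.
\end{proof}

Put $\mu^\pm(t)=e^{-\theta v_Lt}\,\E\Phi_\theta^\pm(\eta_t)$. The two lemmas and (\ref{vpm}) give, for $\theta\ne0$ and $t'\le t$,
\begin{equation}\label{crude}
\frac1\theta\log\frac{\mu^+(t)}{\mu^+(t')}\le C\kappa\ell(t-t'),\qquad
\frac1\theta\log\frac{\mu^-(t)}{\mu^-(t')}\ge-C\kappa\ell(t-t')-C .
\end{equation}
On the initial interval $[0,h]$ we have used $\cP\le3\Phi$. Furthermore, for $\theta>0$ the process $e^{-\theta(v_L+C\kappa\ell)t}\Phi_\theta^+(\eta_t)$ is a supermartingale.

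\section{Relaxation of the front}\label{s5}

Let $\tau=L^2\ell^2$ and $T_0=\lceil\ell\rceil\tau$. Fix $|\theta|\le\theta_0$. We call $\eta$ \emph{regular} if it has the following properties.
\begin{itemize}
\item[(R1)] $|y^+-y^-|\le1$.
\item[(R2)] The two terms of section \ref{s4} satisfy
\begin{align*}
\cS^-&\ge\kappa\big(\ell-\psi(1-\theta)-L^{-1/10}\big)\Phi^-,\\
\cP^+&\ge\kappa\big(\ell+\psi(1-\theta)-L^{-1/10}\big)\Phi^+.
\end{align*}
\item[(R3)] $P_1\eta(x)\ge\min(1-L^{-4},e^{-2\ell-s})$ whenever $s=x-y^++L$ belongs to $[-L^2\ell/2,\,L-4\ell]$.
\end{itemize}

\begin{proposition}\label{reg}
There is a $\delta_1>0$ such that, for every initial condition in $\Omega$, $\eta_{T_0}$ is regular with probability at least $1-L^{-\delta_1}$.
\end{proposition}

\subsection{The hydrodynamic approximation}
Let $u_t=P_{1/N}\eta_t$. The covariance bound in the next proof is the simplest case of the estimates of \cite{fpsv}.

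\begin{lemma}\label{hydro}
The following bounds hold for every initial configuration.
\begin{itemize}
\item[(i)] Let $h=1/N$, and let $0\le f\le CN^{-1/2}$ satisfy $\sum_xf(x)\le1$. Then
\begin{multline*}
\E\Big|\sum_xf(x)\big(\eta_h(x)-u_0(x)\big)\Big|+\E\Big|\sum_xf(x)\big(\eta_h(x)\eta_h(x^+)-u_0(x)^2\big)\Big|\\
\le CN^{-1/4}\log N .
\end{multline*}
\item[(ii)] Let $V$ solve $\partial_tV=\Delta_NV+V(1-V)$ with $V_0=u_0$. Then $\E|u_t(x)-V_t(x)|\le N^{-1/5}$ for $t\le\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{mom}) we may replace $\eta_h$ by $\eta_h^\circ$ in (i). The first sum then has variance at most $\max f$, by (\ref{neg}).

For the second, let $m_t=P_t\eta$. The function $m_t(x)m_t(x')-\E\eta^\circ_t(x)\eta^\circ_t(x')$ of two distinct sites vanishes at time $0$. It solves the equation of two stirring particles, with the source $N^2(m_t(x)-m_t(x'))^2\le C\min(N^2,1/t)$ on adjacent pairs. Two such particles are adjacent at time $t$ with probability at most $C/(N\sqrt t)$. At time $h$ the function is thus at most
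$$
C\int_0^h\frac{\min(N^2,1/t)}{N\sqrt{h-t}}\,dt\le CN^{-1/2}\log N .
$$
Let $X=\sum f(x)\eta_h^\circ(x)\eta^\circ_h(x^+)$ and $\bar X=\sum f(x)u_0(x)u_0(x^+)$. We have shown that $\E X\ge\bar X-CN^{-1/2}\log N$. By (\ref{neg}) for four sites, $\E X^2\le\bar X^2+3\max f$. Hence $\E(X-\bar X)^2\le CN^{-1/2}\log N$. As $|u_0(x^+)-u_0(x)|\le CN^{-1/2}$, part (i) follows.

For (ii), let $R(\eta)(x)=(1-\eta(x))(\eta(x^+)+\eta(x^-))/2$. Then
$$
u_t(x)=P_tu_0(x)+\int_0^tP_{t-t'+h}R(\eta_{t'})(x)\,dt'
$$
up to a martingale term of variance at most $C\ell N^{-1/2}$. By (i) we may replace $R(\eta_{t'})$ by $u_{t'-h}(1-u_{t'-h})$ for $t'\ge h$. So $u$ solves the integral equation for $V$, with an error whose $L^1$ norm is at most $C\ell N^{-1/4}\log N$. Gronwall's lemma multiplies this by $e^\ell$.
\end{proof}

\subsection{Linear estimates}
Put $y_t=y^+(\eta_0)+v_Lt$ and $\xi=y_t-x$. Define the stopping time
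$$T^*=\inf\{t:\,y^+(\eta_t)>y_t+\tfrac1{10}\log L\}.$$
The supermartingale found after (\ref{crude}) gives
\begin{equation}\label{Tstar}
\Pp[T^*\le\tau]\le CL^{-\theta_0/10}.
\end{equation}
Write $B(t)=B_{y_t}(\eta_t)$. For $t<T^*$, Lemma \ref{static} gives $B(t)\le CL^{1/10}$, and all particles satisfy $\xi\ge-\log L$.

Let $I^+=[-\ell,L+\ell]$ and $I^-=[\ell,L-\ell]$. Say that $f(t,\xi)\ge0$ is \emph{admissible} for one of these intervals if it vanishes outside the interior of the interval, solves $\partial_tf+f''+\omega^2f=0$ inside, and is bounded there by $L^{10}$ together with four space derivatives. Put
$$\langle f\rangle_t=\sum_x\eta_t(x)e^{-\gamma\xi}f(t,\xi).$$

\begin{lemma}\label{lin}
Let $0\le t_1\le t_2\le\tau$, and let $f$ be admissible on $[t_1,t_2]$. On the event $\{t_1<T^*\}$,
\begin{align*}
\E[\langle f\rangle_{t_2\wedge T^*}|\cF_{t_1}]&\le\langle f\rangle_{t_1}+e^{-\ell/3}&&\text{for }I^+,\\
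\E[(\langle f\rangle_{t_1}-\langle f\rangle_{t_2\wedge T^*})_+|\cF_{t_1}]&\le e^{-\ell/3}&&\text{for }I^-.
\end{align*}
\end{lemma}

\begin{proof}
Inside the interval, $J(t,x)=e^{-\gamma\xi}f(t,\xi)$ solves $\partial_tJ+\partial_x^2J+J=0$. The drift of $\langle f\rangle_t$ is
$$
\sum_x\eta(x)\Big(\partial_tJ+\Delta_NJ+\frac{J(x^+)+J(x^-)}2\Big)-\sum_x\eta(x)\eta(x^+)\frac{J(x)+J(x^+)}2 .
$$
Before $T^*$, the first sum is $O(L^C/N)$ apart from the sites within $1/N$ of an end point.

For $I^+$, there are no particles near $\xi=-\ell$. The sites near $\xi=L+\ell$ contribute at most $L^CNe^{-L-\ell}\le L^Ce^{-\ell}$. The second sum is nonnegative. This proves the first bound.

For $I^-$, the atoms of $\partial_x^2J$ at the end points are nonnegative, and the other errors there are at most $L^Ce^{-\ell}$. The martingale part has quadratic variation growing at rate at most
$$L^C\sum_{\xi\ge\ell-1}\eta(x)e^{-2\xi}\le L^Ce^{-\ell}.$$
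To bound the second sum, condition on $\cF_{t-h}$ with $h=e^{-\ell/2}$. If $t-h<T^*$, then (\ref{kB}) gives $k_h*\eta_{t-h}\le L^Ce^{-\ell}h^{-1/2}\le h$ on the support of $J$. By (\ref{mom}) the second sum has mean at most $L^Ch$. On $[t_1,t_1+h]$ we bound it by $L^C$.
\end{proof}

\subsection{One period of relaxation}

\begin{lemma}\label{onestep}
For every initial condition, with probability at least $1-CL^{-\theta_0/10}$, either $\eta_\tau$ is regular or $y^+(\eta_\tau)\le y_\tau-\frac19\log L$.
\end{lemma}

\begin{proof}
\emph{Step 1: the amplitude.}
Let $e^\pm(\xi)=\cos(\pi(\xi-L/2)/|I^\pm|)1_{I^\pm}(\xi)$ be the principal Dirichlet eigenfunctions, so that $e^-\le e^+$. Their eigenvalues differ from $-\omega^2$ by $O(\kappa\ell)$, and $\kappa\ell\tau=O(\ell^3/L)$. Put
$$G^\pm(t)=A\omega^{-1}\sum_x\eta_t(x)e^{-\gamma\xi}e^\pm(\xi).$$
Then $G^\pm(t)=G_{y_t}(\eta_t)+O(\ell B(t))$. In particular $G^+(0)\le C\ell$, by Lemma \ref{static}.

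Let $L^2\le t\le\tau$. Take $f$ admissible for $I^+$, with $f(t,\cdot)\le1$ equal to $1$ at distance more than $1$ from the end points. The eigenfunction expansion gives $f(0,\cdot)\le Ce^+$. The sites with $\xi>L+\ell-1$ contribute at most $e^{-\ell}$ to $B(t)$. So by Lemma \ref{lin},
\begin{equation}\label{Bsmall}
\E[B(t);\,t<T^*]\le CL^{-1}G^+(0)+Ce^{-\ell/3}\le C\ell/L .
\end{equation}

Set $t_1=L^2$ and $a=G_{y_{t_1}}(\eta_{t_1})$. We condition on $\cF_{t_1}$, and we may assume that $t_1<T^*$ and $B(t_1)\le L^{-1/2}$. Then $a\le2L^{1/10}$ by Lemma \ref{static}(iii). Apply Lemma \ref{lin} to the two eigenfunctions, multiplied by the appropriate exponentials of time. We get
$$
\E\,G^+(\tau\wedge T^*)\le a+C\ell L^{-1/2},\qquad \E\big(a-G^-(\tau\wedge T^*)\big)_+\le C\ell L^{-1/2}.
$$
As $G^-\le G^+$, it follows that $\E|G^+(\tau\wedge T^*)-a|\le C\ell L^{-1/2}$. Combine this with (\ref{Tstar}), (\ref{Bsmall}) and Lemma \ref{static}(iii). Outside an event of total probability $CL^{-\theta_0/10}$, we have $\tau<T^*$ and
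$$
|Z^\pm_{y_\tau+d}(\eta_\tau)-ae^{-d}|\le L^{-1/4}e^{-d},\qquad|d|\le\ell .
$$
If $a<L^{-1/8}$, the second alternative of the lemma holds. From now on assume that $a\ge L^{-1/8}$, and put $y_*=y_\tau+\log a$. Then
\begin{equation}\label{gumbel}
Z^\pm_{y_*+d}(\eta_\tau)=(1+O(L^{-1/8}))\,e^{-d},\qquad|d|\le\ell/2 .
\end{equation}
In particular $y^\pm(\eta_\tau)=y_*+o(1)$, which gives (R1).

\smallskip
\emph{Step 2: the profile ahead of the bulk.}
Define
$$s=x-(y_t+\log a-L),\qquad \bar W_t(x)=W_L(s).$$
We write $\epsilon$ for any nonnegative random variable with
$$\E[\epsilon;\,\tau<T^*|\cF_{t_1}]\le L^Ce^{-\ell/3},$$
uniformly in the time and site on which it depends.

Let $\tau/3\le t\le\tau$. Let $\phi$ be a fixed smooth bump of width $1$, or the Gaussian kernel of variance $2$ smoothly cut off at distance $\ell/2$. Center it at a point $\xi_0$ for which $L/25\le s\le L-3\ell$. Take $f$ admissible for $I^-$ with $f(t,\xi)=e^{\gamma(\xi-\xi_0)}\phi(x)$. Since $t-t_1\ge c\ell^2L^2$, the eigenfunction expansion gives
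$$
f(t_1,\cdot)\ge(1-L^{-1/2})\,\frac2L\,e^-\int e^-(\xi)f(t,\xi)\,d\xi .
$$
Also $G^-(t_1)\ge(1-L^{-1/4})a$, so that $\langle f\rangle_{t_1}\ge L^{-4}$. By (\ref{L}), $2\omega/(ALN)=Ae^{-L}/\omega$. Lemma \ref{lin} now gives
\begin{equation}\label{weak}
\frac1N\sum_x\eta_t(x)\phi(x)\ge(1-CL^{-1/4}-\epsilon)\int\phi(x)\,\frac{aA}\omega\,e^-(\xi)\,e^{\gamma\xi-L}\,dx .
\end{equation}
The profile multiplying $\phi$ on the right is at least $ce^{-s}$. For $L/30\le s\le L/8$ it equals $(1+O(\ell/L))\bar W_t$, by Lemma \ref{wave}(i).

We turn this into a pointwise bound. Let $V$ be as in Lemma \ref{hydro}(ii), with $V_0=u_t$. If $t<T^*$, then (\ref{kB}) gives $V_{t'}\le eP_{t'}u_t\le L^Ce^{-s}/\sqrt{t'}$ for $t'\le1$. Since $V^2\le V^{3/2}$, Duhamel's formula gives
$$V_1\ge eP_1u_t-L^Ce^{-3s/2}.$$
We bound $P_1u_t$ from below by the local limit theorem and (\ref{weak}) with the Gaussian kernel. The function $e^{-\gamma s}\sin\omega s$ solves $\partial_tu=\partial_x^2u+u$ exactly. The error $N^{-1/5}$ of Lemma \ref{hydro} is much smaller than $e^{-\ell}e^{-L/10}$. We conclude that for $\tau/3+1\le t\le\tau$,
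\begin{equation}\label{bdry}
u_t(x)\ge(1-C_1L^{-1/4}-\epsilon)\bar W_t(x),\qquad L/20\le s\le L/10,
\end{equation}
for some constant $C_1$.

\smallskip
\emph{Step 3: the bulk.}
We claim that for $2\tau/3\le t\le\tau$,
\begin{equation}\label{bulk}
u_t(x)\ge(1-CL^{-1/4}-\epsilon)\bar W_t(x),\qquad -L^2\ell\le s\le L/10 .
\end{equation}
Let $\varphi$ be associated with $W_L$ as in Lemma \ref{wave}, and let $\beta=2\varphi'/\varphi$. For a function $Q(t,s)$, the equation for $W_L$ gives
$$
\big(\partial_t-\partial_x^2-(1-\bar W)\big)(\bar WQ)=\bar W\,(\partial_tQ-Q''-\beta Q').
$$
Fix a smooth $\chi$ with $\chi(s)=s$ for $s\le0$, $0\le\chi''\le1$, and $\chi''=1$ for $s\ge1$. By Lemma \ref{wave}(ii), $\chi''+\beta\chi'\ge c$ for $s\le L/3$. There we also have $\chi'\le L$ and $\chi\le L^2$. So for a small constant $\lambda>0$ the function
$$
Q(t,s)=C_1L^{-1/4}+\exp\big(\lambda-\lambda\chi(s)L^{-2}-\lambda^2(t-\tau/2)L^{-2}\big)
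$$
makes $\bar WQ$ a supersolution on $s\le L/3$. For the exponential term the inequality is strict, with a relative margin $cL^{-2}$. Hence $\bar WQ$ is also a supersolution when $\partial_x^2$ is replaced by $\Delta_N$, up to an error $O(N^{-2})\bar W$. Note that $Q\ge1$ for $t\le\tau/2$.

With $V$ as in step 2,
$$
(\partial_t-\Delta_N)(\bar W-V)=(1-\bar W-V)(\bar W-V)+O(N^{-2}).
$$
Apply the Feynman--Kac formula over one unit of time, from a site with $s<L/20$. Stop the walk when it leaves $s\le L/10$, which has probability at most $Ce^{-L}$. As $V\ge0$, we see that $(\bar W_{t+1}-V_1)_+$ is at most $CN^{-1/2}$ plus the evolution of $(\bar W_t-u_t)_+$ under the potential $1-\bar W$. Now put
$$
E_t=\sup_{s\le L/10}\E\Big[\Big(1-\frac{u_t(x)}{\bar W_t(x)}-Q(t,s)\Big)_+;\,\tau<T^*\Big|\cF_{t_1}\Big].
$$
Use the preceding bound and Lemma \ref{hydro}(ii) for $s<L/20$, and use (\ref{bdry}) for $s\ge L/20$. This gives
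$$E_{t+1}\le(1+CN^{-2})E_t+L^Ce^{-\ell/3}.$$
Since $E_t=0$ for $t\le\tau/2$, we get $E_t\le L^Ce^{-\ell/3}$ up to time $\tau$. In the range of (\ref{bulk}) the exponential term of $Q$ is at most $e^{C\ell-c\ell^2}$. The claim follows.

\smallskip
\emph{Step 4: proof of (R2).}
By (\ref{gumbel}) and Lemma \ref{static}(i),
$$\Phi^\pm(\eta_\tau)=e^{\theta y_*}\Gamma(1-\theta)(1+O(L^{-1/8})).$$
The integrands in $\cS^-$ and $\cP^+$ are nonnegative. We restrict them to $d=y-y_*\in[-\ell/2,\ell/2]$, and in $\cP^+$ also to $|s|\le\ell/4$. We replace $F_y$ by its lower bound $\exp(-(1+CL^{-1/8})e^{-d})$. What remains are sums of $\eta_\tau(x)$ and of $\eta_\tau(x)\eta_\tau(x^+)$ against $\cF_{t_1}$-measurable weights, at sites where $\bar W\ge e^{-2\ell}$. Apply Lemma \ref{hydro}(i), and then (\ref{bulk}) at time $\tau-1/N$. Outside an event of probability $e^{-c\ell}$, we may thus replace $\eta$ by $\bar W$ in these sums, losing a factor $1-CL^{-1/4}$.

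In $\cS^-$ the density is evaluated at $s=\ell+d$. There Lemma \ref{wave} gives
$$
N|W'(M)|\,\bar W=\kappa(\ell+d)e^{-d}(1+O(1/L)).
$$
In $\cP^+$ we have $y-x=L+d-s$. By Lemma \ref{wave} and (\ref{Uint}), up to relative errors $O(1/L)$,
$$
\sum_x\bar W^2\,W^+(y-x)=NAe^{-L-d}\int U(s)^2(\ell-d+s)e^s\,ds=\kappa(\ell-d)e^{-d}.
$$
Finally,
$$
\int_{\mathbb R}(\ell\pm d)\,e^{(\theta-1)d}\exp(-e^{-d})\,dd=\Gamma(1-\theta)\big(\ell\mp\psi(1-\theta)\big),
$$
and the range $|d|>\ell/2$ contributes $O(e^{-c\ell})$. This proves (R2), because $\ell L^{-1/8}=o(L^{-1/10})$.

\smallskip
\emph{Step 5: proof of (R3).}
Apply (\ref{weak}) to unit bumps at integer points, and sum (\ref{bulk}) over unit intervals. By Markov's inequality, outside an event of probability $e^{-c\ell}$, we have $P_1\eta_\tau\ge c\min(1,e^{-s})$ for all $-2\ell\le s\le L-3\ell$.

For the sites further left, start the solution $V$ of Lemma \ref{hydro} at time $\tau-t$, with $t=\ell/100$. Comparison with the spatially constant solution gives
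$$
V_t\ge(1+e^{-t})^{-1}-e^tP_t(\tfrac12-V_0)_+ .
$$
By (\ref{bulk}), $(\frac12-V_0)_+\le\epsilon$ for $-L^2\ell\le s\le-C$. Hence $1-u_\tau(x)$ has mean at most $Ce^{-\ell/100}$ on $\{\tau<T^*\}$, for $-2L^2\ell/3\le s\le-\ell/2$. Sum over these sites and use Markov's inequality again. Outside an event of probability $e^{-c\ell}$, we get $P_1\eta_\tau=P_{1-1/N}u_\tau\ge1-L^{-4}$ for all $-3L^2\ell/5\le s\le-\ell$. As $y^+(\eta_\tau)=y_*+o(1)$, this proves (R3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
By (\ref{crude}) with the exponent $-\theta_0$,
$$\Pp\big[y^-(\eta_\tau)<y^-(\eta_0)+v_L\tau-\tfrac1{18}\log L\big]\le CL^{-\theta_0/18}.$$
Apply this bound and Lemma \ref{onestep} to $\lceil\ell\rceil$ consecutive periods of length $\tau$. With probability at least $1-C\ell L^{-\theta_0/18}$, each period either ends in a regular configuration or decreases $y^+-y^-$ by at least $\frac1{18}\log L$. This difference always lies in $[-C,2\ell]$. So some period ends in a regular configuration. After that the difference is at most $1$, the second alternative is impossible, and all later periods end in a regular configuration.
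\end{proof}

\subsection{Proof of Proposition \ref{expmom}}
Let $\theta\ne0$. Put $(\overline\mu,\underline\mu)=(\mu^+,\mu^-)$ if $\theta>0$, and $(\overline\mu,\underline\mu)=(\mu^-,\mu^+)$ if $\theta<0$. Then (\ref{crude}) bounds the growth of $\overline\mu$ and the decay of $\underline\mu$. By Lemma \ref{static}, $\overline\mu\le e^{C\ell}\underline\mu$.

Let $t\ge T_0$ and condition on $\cF_{t-T_0}$. The Cauchy--Schwarz inequality, Proposition \ref{reg} and (\ref{crude}) with the exponent $2\theta$ give, for both signs,
\begin{equation}\label{bad}
e^{-\theta v_Lt}\,\E[\Phi^\pm(\eta_t);\,\eta_t\text{ not regular}]\le CL^{-\delta_1/2}\,\overline\mu(t-T_0).
\end{equation}
Here we used that $y^-\le y^++C$ and that $\kappa\ell T_0\to0$.

Now insert (\ref{vpm}) and Lemma \ref{pair} in Lemma \ref{gen}. On regular configurations use (R2), which cancels the terms $\pm\kappa\ell$. On the others use $\cS,\cP\ge0$ and (\ref{bad}). With $\lambda=-\kappa\theta\psi(1-\theta)$ and $\varepsilon=\kappa L^{-\delta_0}$, for a small $\delta_0>0$, we obtain
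\begin{align*}
\overline\mu'(t)&\le\lambda\overline\mu(t)+|\theta|\varepsilon\big(\overline\mu(t)+\overline\mu(t-T_0)\big),\\
\underline\mu'(t)&\ge\lambda\underline\mu(t)-|\theta|\varepsilon\big(\underline\mu(t)+\overline\mu(t-T_0)\big).
\end{align*}
Up to time $T_1=(\ell+2)T_0$ we use (\ref{crude}) instead. This costs a factor $e^{C|\theta|}$, since $\kappa\ell T_1\to0$. Gronwall's lemma applied to $\sup_{t'\le t}e^{-\lambda t'}\overline\mu(t')$ gives
$$\overline\mu(t)\le\overline\mu(0)\,e^{\lambda t+C|\theta|(1+\varepsilon t)}.$$

By (R1) and (\ref{bad}), $\overline\mu(t)\le C\underline\mu(t)+CL^{-\delta_1/2}\overline\mu(t-T_0)$. By (\ref{crude}), $\underline\mu(t-T_0)\le C\underline\mu(t)$. So the ratio $R=\overline\mu/\underline\mu$ satisfies
$$R(t)\le C+CL^{-\delta_1/2}R(t-T_0).$$
Since $R\le e^{C\ell}$, it follows that $R(t)\le C$ for $t\ge T_1-T_0$. For $t\ge T_1$ we then have $\overline\mu(t-T_0)\le C\underline\mu(t)$, and therefore
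$$\underline\mu(t)\ge\underline\mu(0)\,e^{\lambda t-C|\theta|(1+\varepsilon t)}.$$
The proposition follows, because $\Phi^\pm=\exp(\theta y^++O(|\theta|\ell))$. \qed

\section{Loss of memory}\label{s6}

\subsection{Width of the front}
By Proposition \ref{expmom} and Lemma \ref{static}(ii), for every initial condition,
\begin{equation}\label{speed}
\Pp[|r_t-r_0-2t|>t/10]\le e^{-ct},\qquad t\ge CL .
\end{equation}

\begin{lemma}\label{growth}
Starting from one particle, $\Pp[|\eta_t|<cNt]\le e^{-ct}$ for $t\ge CL$.
\end{lemma}

\begin{proof}
Start from $n$ particles and let $k=\min(n,N)$. It is enough to show that, with probability at least $c$, at least $ck$ particles are born in one unit of time. Indeed, $O(L)$ such successes bring the population to $N$, and each further success adds $cN$.

Let $1/2\le t\le1$, $m=P_t\eta$ and $J=\{x:m(x^+)\le1/2\}$. We have $\sum_Jm\ge ck$. In fact, either $J=\Lambda$, or the Lipschitz function $m$ goes from $1/2$ to $1/4$, which takes at least $cN$ sites. Let
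$$X_t=\sum_{x\in J}\eta_t^\circ(x)(1-\eta_t^\circ(x^+)).$$
By (\ref{neg}), $\E X_t\ge\frac12\sum_Jm$ and $\E X_t^2\le(\sum_Jm)^2+\sum_Jm$. The Paley--Zygmund inequality gives $\Pp[X_t\ge c_1k]\ge c_1$ for some $c_1\in(0,1)$.

Let $n_t$ count the births. Its jump rate is at least $(X_t-n_t)/2$. Put $c_2=c_1^2/32$ and $P=\Pp[n_1\ge c_2k]$. Then
$$
c_2k+P\ge\E\min(n_1,\lceil c_2k\rceil)\ge\tfrac14(c_1-c_2)k\,(c_1-P).
$$
So either $P\ge c_1/2$ or $P\ge c_2k\ge c_2$.
\end{proof}

\begin{lemma}\label{fill}
Starting from one particle at $0$, $\Pp[x\notin\eta_t]\le e^{-c\sqrt t}$ for $t\ge CL^2$ and $|x|\le3t/2$.
\end{lemma}

\begin{proof}
By symmetry let $x\ge0$. By (\ref{speed}), the rightmost particle visits $x$ before time $4t/5$, except with probability $e^{-ct}$. By the strong Markov property and monotonicity, it is enough to treat $x=0$.

Run the process forward from $(0,0)$, and its dual backward from $(0,t)$, each for a time $\sqrt t$. By (\ref{speed}) and Lemma \ref{growth}, except with probability $Ce^{-c\sqrt t}$, each produces a set of at least $cN\sqrt t$ sites inside $[-3\sqrt t,3\sqrt t]$. Between any two such sites, the kernel of $P_{t-2\sqrt t}$ is at least $c/(N\sqrt t)$. By the last inequality in (\ref{neg}), the exchanges in the middle time interval fail to connect the two sets with probability at most $e^{-cN\sqrt t}$.
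\end{proof}

\begin{proof}[Proof of Proposition \ref{memory}(i)]
Let $CL^2\le K\le t$. Apply Lemma \ref{fill} to the rightmost particle at time $t-K$, and apply (\ref{speed}) to $[t-K,t]$. Except with probability $CNKe^{-c\sqrt K}$, all sites of $[\hat r_t-3.4K,\hat r_t-0.6K]$ are occupied at time $t$. Using this for $K,2K,4K,\dots$ up to $t$, we cover $[\hat r_t-1.7t,\hat r_t-K]$.

Moreover, except with probability $CNte^{-c\sqrt t}$, we have $\hat r_t\le2.1t$ and the interval $[-1.5t,1.5t]$ is full. Following the exchanges backward shows that a site to the left of $-t$ is empty with total probability at most $CNe^{-ct}$. Together these events imply $D_t\le K$. The factors $N$ are absorbed because $\sqrt K\ge CL$ with $C$ large.

If $K>t$, first moment bounds show that $\hat r_t\le3K$ and that all sites to the left of $-3K$ are occupied, except with probability $CNe^{-cK}$. In this case $D_t\le6K+1$.
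\end{proof}

\subsection{Comparison of initial conditions}

\begin{lemma}\label{compare}
If $\eta\in\Omega$ is arbitrary and $\eta'$ satisfies (R3), then for $t\ge0$,
$$H_{t+1}(\eta)-y^+(\eta)\le H_{t+1}(\eta')-y^+(\eta')+C\ell .$$
\end{lemma}

\begin{proof}
Translate the configurations so that $y^+(\eta)\in[-1,0]$ and $y^+(\eta')\in[5\ell,5\ell+1]$. It is enough to show that $H_{t+1}(\eta)\le H_{t+1}(\eta')+C$. Let $m=\E\eta_1$ and $m'=P_1\eta'$. By (\ref{mom}), (\ref{kB}) and Lemma \ref{static}(ii), $m(x)\le Ce^{-x}/N$. Put $K=L^2\ell/3$. By (R3) and (\ref{L}),
\begin{equation}\label{dom}
m'(x)\ge\min\big(1-L^{-4},\,L^4m(x)\big),\qquad -K\le x\le\ell .
\end{equation}

Take $\hat\eta_t$ independent of $\eta_1$ and $\eta_1'$, and let $\mathcal B_u=u+\hat r_t-\hat\eta_t$. This set is contained in $[u,\infty)$ and contains all sites of $[u+D_t,\infty)$. By (\ref{dual}),
$$
H_{t+1}(\eta)-H_{t+1}(\eta')=\frac1N\sum_{u\in\Lambda}\big(\Pp[\eta_1\cap\mathcal B_u\ne\emptyset]-\Pp[\eta'_1\cap\mathcal B_u\ne\emptyset]\big).
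$$
The terms with $u>\ell$ are at most $Ce^{-u}$. The terms with $u<-K$ contribute at most $\E(D_t-K-r(\eta_1'))_++1$. This is bounded, by Proposition \ref{memory}(i) and because $r(\eta')\ge-2L$.

For $-K\le u\le\ell$, condition on $\mathcal B_u$ and let $\Sigma$ be the sum of $m$ over $\mathcal B_u\cap[-K,\ell]$. The first probability is at most $\min(1,\Sigma)+Ce^{-\ell}$. By (\ref{neg}) and (\ref{dom}), the second is at least $\min(1-L^{-4},1-e^{-L^4\Sigma})$. Their difference is at most $2L^{-4}$, so these terms contribute $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{memory}(ii)]
Let $\bar a_t=\sup_\Omega(H_t-y^+)$, and let $O_t$ be the oscillation of $H_t-y^+$. The bound (\ref{crudeH}) used only part (i), and it gives $O_t\le CL^2$. By the Markov property and Proposition \ref{expmom},
$$
H_{t+T_0}(\eta)-y^+(\eta)=v_LT_0+O(\ell)+\E_\eta[(H_t-y^+)(\eta_{T_0})].
$$
The last expectation is at most $\bar a_t$. For $t\ge1$ it is at least $\bar a_t-C\ell-L^{-\delta_1}O_t$, by Lemma \ref{compare} and Proposition \ref{reg}. Therefore
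$$O_{t+T_0}\le C\ell+L^{-\delta_1}O_t,$$
and a bounded number of iterations gives $O_t\le C\ell$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bg} J. B\'erard and J.-B. Gou\'er\'e, \emph{Brunet--Derrida behavior of branching-selection particle systems on the line}, Comm. Math. Phys. 298 (2010), 323--342.

\bibitem{br} J. B\'erard and A. F. Ram\'\i rez, \emph{Fluctuations of the front in a one-dimensional model for the spread of an infection}, Ann. Probab. 44 (2016), 2770--2816.

\bibitem{bbs} J. Berestycki, N. Berestycki and J. Schweinsberg, \emph{The genealogy of branching Brownian motion with absorption}, Ann. Probab. 41 (2013), 527--618.

\bibitem{bcdls} M. Bramson, P. Calderoni, A. De Masi, P. Ferrari, J. Lebowitz and R. Schonmann, \emph{Microscopic selection principle for a diffusion-reaction equation}, J. Stat. Phys. 45 (1986), 905--920.

\bibitem{bd} \'E. Brunet and B. Derrida, \emph{Shift in the velocity of a front due to a cutoff}, Phys. Rev. E 56 (1997), 2597--2604.

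\bibitem{bdmm} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier, \emph{Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts}, Phys. Rev. E 73 (2006), 056126.

\bibitem{cf} C. Cammarota and P. A. Ferrari, \emph{Invariance principle for the branching exclusion process}, Stochastic Process. Appl. 38 (1991), 1--11.

\bibitem{cqr} F. Comets, J. Quastel and A. F. Ram\'\i rez, \emph{Fluctuations of the front in a one dimensional model of $X+Y\to2X$}, Trans. Amer. Math. Soc. 361 (2009), 6165--6189.

\bibitem{ds} D. Dauvergne and A. Sly, \emph{Spread of infections in a heterogeneous moving population}, arXiv:2105.11947.

\bibitem{dsi} B. Derrida and D. Simon, \emph{The survival probability of a branching random walk in presence of an absorbing wall}, Europhys. Lett. 78 (2007), 60006.

\bibitem{fpsv} P. A. Ferrari, E. Presutti, E. Scacciatelli and M. E. Vares, \emph{The symmetric simple exclusion process, I: Probability estimates}, Stochastic Process. Appl. 39 (1991), 89--105.

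\bibitem{ha} O. Hallatschek, \emph{The noisy edge of traveling waves}, Proc. Natl. Acad. Sci. USA 108 (2011), 1783--1787.

\bibitem{jmr} M. Jara, G. Moreno and A. F. Ram\'\i rez, \emph{Front propagation in an exclusion one-dimensional reactive dynamics}, arXiv:math/0703173.

\bibitem{ks} H. Kesten and V. Sidoravicius, \emph{A shape theorem for the spread of an infection}, Ann. of Math. 167 (2008), 701--766.

\bibitem{li} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, New York, 1985.

\bibitem{mskb} J. Mai, I. M. Sokolov, V. N. Kuzovkov and A. Blumen, \emph{Front form and velocity in a one-dimensional autocatalytic $A+B\to2A$ reaction}, Phys. Rev. E 56 (1997), 4130--4134.

\bibitem{ma} P. Maillard, \emph{Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection}, Probab. Theory Related Fields 166 (2016), 1061--1173.

\bibitem{mmq} C. Mueller, L. Mytnik and J. Quastel, \emph{Effect of noise on front propagation in reaction-diffusion equations of KPP type}, Invent. Math. 184 (2011), 405--453.

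\bibitem{pa} D. Panja, \emph{Effects of fluctuations on propagating fronts}, Phys. Rep. 393 (2004), 87--174.

\end{thebibliography}

\end{document}
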